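\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{A Proof of Knuth's Conjecture on Factorials and Square Roots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent
Knuth conjectured in 1964 that every positive integer can be written with a single $4$, using only factorials, square roots, and the floor function. We prove this conjecture. The conclusion also holds for every starting integer at least $3$, and with $b$th roots in place of square roots for every fixed integer $b\geq2$.
\end{abstract}

\section{Introduction}

Start from the number $4$ and apply factorials, square roots, and the floor function in any order, taking factorials only of integers. For example, $5=\lfloor((4!)!)^{1/32}\rfloor$ is obtained with five square roots. Knuth conjectured that every positive integer arises in this way, and found representations of all positive integers up to $207$ \cite{Knuth}. The conjecture is recorded in OEIS A005244's companion literature on generated sets only informally, but it has its own entry, A139004, where Schoenfield's table extends to $1000$ \cite{OEIS}. It is also a textbook example of a search problem with an infinite state space \cite{RussellNorvig}. We know of no earlier progress beyond finite computations.

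\begin{theorem}\label{thm:main}
Let $b\geq2$ be an integer. Let $A$ be a set of positive integers that contains an integer at least $3$ and is closed under
\[
N\mapsto N!\qquad\text{and}\qquad N\mapsto\lfloor N^{1/b}\rfloor.
\]
Then $A$ contains every positive integer. In particular, Knuth's conjecture is true.
\end{theorem}

In the coordinate $\log_b\log N$, a root is a translation by $-1$ and a factorial is very nearly a smooth expanding map. We count the intervals of length $2^{-n}$, modulo $1$, that are occupied by very large elements of $A$, and call this number $F(n)$. Varying the number of roots between successive factorials produces many compositions, which we tell apart by their Schwarzian derivatives. This gives $\log F(n)\gg n/\log n$ for infinitely many $n$. If $A$ omits an integer, however, the occupied set has gaps at every scale. Compositions with almost equal slopes place many translated copies of a piece of this set inside the set itself, and because of the gaps these copies together are much larger than any one of them. Iterating this comparison gives $\log F(n)=o(n/\log n)$, a contradiction.

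The rate $n/\log n$ comes from rounding. To carry $n$ bits of precision through a factorial, we must apply it to an integer with at least about $n$ bits, and the step then magnifies distances by a factor of at least about $n$. Thus $n$ bits suffice for only about $n/\log n$ factorials.

Sets of integers generated by affine operations go back to Klarner and Rado \cite{KlarnerRado}; see \cite{Lagarias} for their history. Shamazov and Talambutsa \cite{ShamazovTalambutsa} and Korsky \cite{Korsky} bound such sets from below by finding many different compositions of one slope. Section~\ref{sec:iteration} uses an approximate form of that device. As a statement about dense orbits of expanding maps, Theorem~\ref{thm:main} resembles Furstenberg's theorem on multiplication by $2$ and $3$ \cite{Furstenberg}, although our maps are nonlinear and do not commute.

The methods nearest to ours come from fractal geometry. B\'ar\'any, Kolossv\'ary, and Troscheit \cite{BKT} separate the compositions in an analytic iterated function system by means of $f''/f'$, and K\"aenm\"aki \cite{Kaenmaki} does so with the Schwarzian derivative. Lemma~\ref{lem:separation} is an argument of this type. The strategy of linearizing separated maps and then applying a growth theorem for sums is due to Hochman \cite{Hochman2014,Hochman2017} and was extended to analytic systems by Rapaport \cite{Rapaport}. Rossi and Shmerkin \cite{RossiShmerkin} prove such a growth theorem for porous sets. These growth theorems assume exponentially many maps or summands at resolution $2^{-n}$, which rounding rules out here. We use instead an elementary sumset inequality with no error term, Lemma~\ref{lem:sumset}, whose proof ends with an estimate similar to those used for the discrete cube in \cite{Woodall,HajelaSeymour}. None of the results cited here is assumed below.

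\section{A Double-Logarithmic Coding}

Fix $b$ and $A$ as in Theorem~\ref{thm:main}. Implied constants, and the thresholds implicit in the word ``large,'' depend only on $b$ and $A$. We write $\log$ for the natural logarithm and $\|y\|$ for the distance from $y$ to $\Z$. An \emph{$r$-cell} is an interval $[jr,(j+1)r)$ with $j\in\Z$, and $|Y|_r$ is the number of $r$-cells that meet $Y$.

Define
\[
E=\{s\in\mathbb R:\lfloor\exp(b^s)\rfloor\in A\},
\qquad
K_n=\bigl(E\cap[n,\infty)\bigr)+\Z,
\qquad
F(n)=|K_n\cap[0,1)|_{2^{-n}}.
\]
The identity $\lfloor\lfloor y\rfloor^{1/b}\rfloor=\lfloor y^{1/b}\rfloor$ gives $E-1\subseteq E$. Since $N!>N$ for $N\geq3$, the set $E$ is unbounded above. The sets $K_1\supseteq K_2\supseteq\cdots$ are therefore nonempty and $1$-periodic, and
\begin{equation}\label{eq:descent}
K_n\cap(-\infty,n]\subseteq E.
\end{equation}

For $s>0$, write $x=b^s$ and define
\[
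\varphi(s)=\frac{x+\log(x-1)}{\log b}.
\]
Differentiation gives
\begin{equation}\label{eq:phi}
\varphi'(s)=\frac{x^2}{x-1},
\qquad
\frac{\varphi''(s)}{\varphi'(s)}=\frac{x-2}{x-1}\log b.
\end{equation}
In particular, $x\leq\varphi'(s)\leq2x$ when $x\geq2$.

\begin{lemma}\label{lem:step}
If $s\in E$ and $x=b^s$ is large, then $\varphi(s)$ lies within $2^{-x}$ of a point of $E\cap[x/b,\infty)$.
\end{lemma}

\begin{proof}
The integer $N=\lfloor e^x\rfloor$ belongs to $A$, so $s'=\log_b\log N!$ belongs to $E$. Stirling's formula gives $\log N!=e^x(x-1)+O(x)$, and hence $s'=\varphi(s)+O(e^{-x})$. The lemma follows because $e>2$ and $\log b<b$.
\end{proof}

One factorial magnifies a small piece of $K_n$ to unit size. This bounds all local counts in terms of $F$.

\begin{lemma}\label{lem:local}
Let $m$ be large and let $2^{-n}\leq r\leq2^{-m}$. Every interval $J$ of length $r$ satisfies
\[
|K_n\cap J|_{2^{-m}r}\ll F(m).
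\]
\end{lemma}

\begin{proof}
An integer translation of $J$ changes the left side by at most a factor of $2$. We may thus assume that $b^{-2}/r\leq b^s\leq1/r$ on $J$. Then $J\subseteq(-\infty,n]$, and on $J$ we have $\varphi'\asymp1/r$ and $b^s\geq bm$. By \eqref{eq:descent} and Lemma~\ref{lem:step}, every point of $\varphi(K_n\cap J)$ is within $2^{-m}$ of $K_m$. Since $\varphi(J)$ has bounded length,
\[
|K_n\cap J|_{2^{-m}r}\ll|\varphi(K_n\cap J)|_{2^{-m}}\ll F(m).\qedhere
\]
\end{proof}

The second term of Stirling's formula provides a first, weak lower bound.

\begin{lemma}\label{lem:weak}
We have $F(n)\gg\sqrt n$.
\end{lemma}

\begin{proof}
Let $n$ be large, choose $s\in K_n\cap[0,1)$, and set $z_i=\varphi(s+i)$. Consider the integers $i$ with $2^{n/3}\leq b^i\leq2^{2n/3}$. There are $\gg n$ of them. By \eqref{eq:descent} and Lemma~\ref{lem:step}, both $z_i$ and $z_{i+1}$ lie within $2^{-n}$ of points of $K_n$. Assign to $i$ the pair of $2^{-n}$-cells containing these points, reduced modulo $1$.

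With $x=b^{s+i}$, we have
\[
z_{i+1}-bz_i=\log_b(bx-1)-b\log_b(x-1)
\equiv(1-b)s+\frac{b-b^{-1}}{x\log b}+O(x^{-2})\pmod 1.
\]
For different $i$, these numbers are $\gg2^{-2n/3}$ apart modulo $1$. The pair of cells determines $z_{i+1}-bz_i$ modulo $1$ up to $O(2^{-n})$, so different indices receive different pairs. Thus $F(n)^2\gg n$.
\end{proof}

\section{Separation}\label{sec:separation}

Let $\ell$ be a large integer and let $n=256\ell$. Let $H=b^h$ be the least power of $b$ with $H\geq b^3n$, let $T$ be the largest integer with $H^{22T}\leq2^\ell$, and set $Q=H^{2T}$. Then
\begin{equation}\label{eq:parameters}
Q^{11}\leq2^\ell,
\qquad
T\sim\frac{\ell}{22\log_2\ell}.
\end{equation}
On $[h-2,h+4]$ we have $\varphi'\asymp H$, and the next three derivatives of $\varphi$ are $O(H)$.

Fix an interval $J=[s_*,s_*+2^{-\ell}]$. For each of the $2^T$ words $(i_1,\ldots,i_T)\in\{h,h+1\}^T$, define functions near $s_*$ by
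\[
w_0(s)=s,\qquad u_t=w_{t-1}+\nu_t,\qquad w_t=\varphi\circ u_t
\qquad(1\leq t\leq T),
\]
where $\nu_t$ is the integer for which $u_t(s_*)\in[i_t,i_t+1)$. The \emph{map of the word} is
\[
w=w_T-\lfloor w_T(s_*)\rfloor.
\]

If $u\in[h,h+2)$, then $\varphi([u-1,u+1])$ contains $[\varphi(u)-2,\varphi(u)+2]$. Pulling back one step at a time, we obtain an interval $J_w\ni s_*$ that $w$ maps onto $[w(s_*)-2,w(s_*)+2]$, and on which every $u_t$ takes values in $[h-1,h+3]$. On $J_w$, induction and the chain rule give $|w_t^{(j)}|\leq H^{2jt}$ for $1\leq j\leq4$. Indeed, the bounds for $w_{t-1}$ imply $|w_t^{(j)}|\ll H\cdot H^{2j(t-1)}$. Hence
\begin{equation}\label{eq:derivatives}
w'\geq1,\qquad |w^{(j)}|\leq Q^j\quad(1\leq j\leq4).
\end{equation}
It follows that $J\subseteq J_w$ and $w(J)\subseteq[w(s_*),w(s_*)+1]\subseteq[0,2)$.

Each step expands by a factor $\asymp H$. For $y,y'\in J_w$, equation \eqref{eq:phi} therefore gives
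\[
|\log w'(y)-\log w'(y')|
\ll\sum_{t=1}^T|u_t(y)-u_t(y')|
\ll H^{-1}|w(y)-w(y')|.
\]
In particular, $w'$ varies by less than a factor of $2$ on $J_w$. Consequently, if $s\in J$, $D=w'(s)$, and $|Dv|\leq1/2$, then $s+v\in J_w$ and
\begin{equation}\label{eq:linear}
|w(s+v)-w(s)-Dv|\leq(Dv)^2.
\end{equation}

The accumulated rounding error is small:
\begin{equation}\label{eq:rounding}
\dist(w(y),K_n)\leq2^{-n}\qquad(y\in K_\ell\cap J_w).
\end{equation}
To see this, suppose that $u_t(y)$ is within $H^{2t-2}2^{-2n}$ of a point $y'\in K_\ell$, as it is for $t=1$. Then $y'\in[h-2,h+4]$, so $y'\in E$ by \eqref{eq:descent}, and $b^{y'}\geq bn$. By Lemma~\ref{lem:step}, $\varphi(y')$ is within $2^{-2n}$ of a point of $K_n$. Thus $w_t(y)$ is within $H^{2t}2^{-2n}$ of that point. Since $K_n\subseteq K_\ell$, the induction continues, and the final error is at most $Q2^{-2n}\leq2^{-n}$.

To distinguish words, we use the Schwarzian derivative divided by the square of the first derivative:
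\[
\sigma(f)=\frac{f'''}{(f')^3}-\frac32\,\frac{(f'')^2}{(f')^4}.
\]
It vanishes on translations and obeys the chain rule
\[
\sigma(f\circ g)=\sigma(f)\circ g+\frac{\sigma(g)}{(f'\circ g)^2}.
\]
From \eqref{eq:phi} we obtain $\sigma(\varphi)(s)=q(b^s)$ and $\varphi'(s)^{-2}=p(b^s)$, where
\[
q(x)=-\frac{(\log b)^2}{2}\cdot\frac{x^2-6x+4}{x^4},
\qquad
p(x)=\frac{(x-1)^2}{x^4}.
\]

\begin{lemma}\label{lem:separation}
If $w$ and $\tilde w$ are the maps of two different words, then for every $s\in J$,
\[
\max\bigl\{\|w(s)-\tilde w(s)\|,\ |\sigma(w)(s)-\sigma(\tilde w)(s)|\bigr\}>Q^{-2}.
\]
\end{lemma}

\begin{proof}
Evaluate all functions at $s$, and mark those of the second word with tildes. Set $x_t=b^{u_t}$ and $\sigma_t=\sigma(w_t)$. Then $x_t\asymp H$, $\sigma_0=0$, and
\begin{equation}\label{eq:cocycle}
\sigma_t=q(x_t)+p(x_t)\sigma_{t-1}.
\end{equation}
Thus $\sigma_t=O(H^{-2})$ and $\sigma_t=q(x_t)+O(H^{-4})$, uniformly in $t$. Define
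\[
d_t=\max\{\|w_t-\tilde w_t\|,\ |\sigma_t-\tilde\sigma_t|\}.
\]
We claim that if $t\geq1$ and $d_t\leq H^{-4}$, then
\begin{equation}\label{eq:peel}
|u_t-\tilde u_t|\leq d_t
\qquad\text{and}\qquad
d_{t-1}\leq H^3d_t.
\end{equation}

The hypothesis gives $|q(x_t)-q(\tilde x_t)|\ll H^{-4}$. Since $q'\asymp H^{-3}$ between $x_t$ and $\tilde x_t$, we have
\[
|w_t-\tilde w_t|\asymp|x_t-\tilde x_t|\ll H^{-1}.
\]
The integer nearest to $w_t-\tilde w_t$ is therefore $0$, and so $|w_t-\tilde w_t|\leq d_t$. It follows that $|x_t-\tilde x_t|\ll d_t$ and
\[
\|w_{t-1}-\tilde w_{t-1}\|\leq|u_t-\tilde u_t|\leq d_t.
\]
Subtracting the two instances of \eqref{eq:cocycle} now gives $p(x_t)(\sigma_{t-1}-\tilde\sigma_{t-1})=O(d_t)$. As $p(x_t)\asymp H^{-2}$, this proves \eqref{eq:peel}.

Suppose that $d_T\leq Q^{-2}=H^{-4T}$. Descending induction gives $d_t\leq H^{-T-3t}\leq H^{-4}$ and $|u_t-\tilde u_t|<1$ for all $1\leq t\leq T$. But $u_t-\tilde u_t=\pm1$ at the first position where the words differ.
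\end{proof}

An \emph{$\ell$-cluster} is a set of four points whose mutual distances lie in $[2^{-64\ell},2^{-\ell}]$. The values of a map on a cluster determine its first three derivatives accurately enough for Lemma~\ref{lem:separation} to apply.

\begin{lemma}\label{lem:cluster}
Every $\ell$-cluster contains a point $s$ with the following property. There are a set $Z\subseteq[0,2)$ of at least $2^{T/4}$ points, no two in the same $2^{-200\ell}$-cell, and slopes $D_z\in[1,2^\ell]$ for $z\in Z$, such that
\begin{equation}\label{eq:copies}
\dist(z+D_zv,K_n)\leq(D_zv)^2+2^{-n}
\end{equation}
whenever $s+v\in K_\ell$ and $|D_zv|\leq1/2$.
\end{lemma}

\begin{proof}
Let the cluster be $s_1<s_2<s_3<s_4$, and take $s_*=s_1$ in the construction above. Assign to each word the four $2^{-200\ell}$-cells containing $w(s_1),\ldots,w(s_4)$.

Suppose that two different words receive the same four cells, and let $g=w-\tilde w$. For $0\leq j\leq3$, the mean value theorem for divided differences gives a point of $J$ at which
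\[
|g^{(j)}|\ll2^{-200\ell}2^{64j\ell}\leq2^{-8\ell}.
\]
Also $|g^{(j+1)}|\leq2Q^4$ by \eqref{eq:derivatives}, and $J$ has length at most $Q^{-11}$. Hence $|g^{(j)}|\ll Q^{-7}$ throughout $J$. Regard $\sigma(f)$ as a function of $(f',f'',f''')$. Its partial derivatives are $O(Q^4)$ on the convex region given by \eqref{eq:derivatives}, so $|\sigma(w)-\sigma(\tilde w)|\ll Q^{-3}$ on $J$. Together with $|g|\ll Q^{-7}$, this contradicts Lemma~\ref{lem:separation}.

The assignment is thus injective. For some point $s$ of the cluster, the values $w(s)$ must occupy at least $2^{T/4}$ cells. Choose one word for each occupied cell, and set $z=w(s)$ and $D_z=w'(s)$. Then \eqref{eq:copies} follows from \eqref{eq:linear} and \eqref{eq:rounding}.
\end{proof}

If a set meets seven $2^{-64\ell}$-cells inside one $2^{-\ell}$-cell, then points from the first, third, fifth, and seventh form a cluster. Hence
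\begin{equation}\label{eq:nocluster}
|Y|_{2^{-64\ell}}\leq6\,|Y|_{2^{-\ell}}
\qquad\text{if $Y$ contains no $\ell$-cluster.}
\end{equation}

\begin{lemma}\label{lem:lower}
We have $\log F(n)\gg n/\log n$ for infinitely many $n$.
\end{lemma}

\begin{proof}
Since $6<\sqrt{64}$, Lemma~\ref{lem:weak} implies that $F(64\ell)>6F(\ell)$ for infinitely many $\ell$. For such $\ell$, the inclusion $K_{64\ell}\subseteq K_\ell$ and \eqref{eq:nocluster} show that $K_\ell$ contains an $\ell$-cluster. Apply Lemma~\ref{lem:cluster} with $v=0$. Every point of $Z$ is within $2^{-n}$ of $K_n$, where $n=256\ell$, so $F(n)\gg2^{T/4}$. Now use \eqref{eq:parameters}.
\end{proof}

\section{Gaps and Sumsets}

Let $L$ be a positive integer. Call a finite set $X\subseteq\Z$ \emph{$L$-gapped} if every subset $X'\subseteq X$ with at least two elements has two consecutive elements at distance at least $\diam(X')/L$. This property passes to subsets and is preserved by reflection.

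\begin{lemma}\label{lem:sumset}
If $X$ and $Y$ are $L$-gapped, then
\[
|X+Y|\geq|X|\,|Y|^c,
\qquad\text{where }c=\frac1{2(L^2+1)}.
\]
\end{lemma}

\begin{proof}
We use induction on $|Y|$. We may assume that $X$ is nonempty and $|Y|\geq2$. Let $d=\diam Y$, and cut $X$ at every gap longer than $d$. The resulting pieces have diameter at most $Ld$, and their sums with $Y$ are disjoint. It is enough to treat one piece, so assume that $\diam X\leq Ld$.

Cut $Y$ at a gap of length $g\geq d/L$ into a left part $Y_1$ and a right part $Y_2$. After reflecting both $X$ and $Y$ if necessary, we have $\theta=|Y_2|/|Y|\in(0,1/2]$. Set $R=L^2+1$ and
\[
\xi_j=\min X+jg,
\qquad
\tau_j=\frac{|X\cap[\xi_j,\infty)|}{|X|}
\qquad(0\leq j\leq R).
\]
Then $\tau_0=1$ and $\tau_R=0$. For $j<R$, the sets
\[
\bigl(X\cap(-\infty,\xi_{j+1})\bigr)+Y_1
\qquad\text{and}\qquad
\bigl(X\cap[\xi_j,\infty)\bigr)+Y_2
\]
are disjoint, because $\xi_{j+1}+\max Y_1=\xi_j+\min Y_2$. The induction hypothesis gives
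\[
\frac{|X+Y|}{|X|\,|Y|^c}\geq(1-\tau_{j+1})(1-\theta)^c+\tau_j\theta^c.
\]
If the left side were less than $1$, then for every $j<R$ we would have
\[
\theta^c\tau_j-\tau_{j+1}<1-(1-\theta)^c\leq2c\theta.
\]
Multiply by $\theta^{c(R-1-j)}\leq1$ and sum over $j$. The sum telescopes to give $\theta^{cR}<2cR\theta$. This says that $\theta^{1/2}<\theta$, which is false.
\end{proof}

A single integer missing from $A$ makes every small discretized piece of $K_n$ gapped, uniformly in $n$.

\begin{lemma}\label{lem:gaps}
Suppose that $A$ omits a positive integer. Then there is an $L$ with the following property. Let $r\geq2^{-n}$, and let $X\subseteq\Z$ be finite. If $r\diam X\leq1/L$ and every point of $rX$ is within $2r$ of $K_n$, then $X$ is $L$-gapped.
\end{lemma}

\begin{proof}
Let $M\notin A$. Repeated roots lead to $1$, so $M\geq2$. The interval
\[
\bigl(\log_b\log M,\ \log_b\log(M+1)\bigr)
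\]
is disjoint from $E$. Since $E-1\subseteq E$, so are its translates by positive integers. Fix a closed subinterval $U$ of length $\eta\in(0,1]$. There is an $\varepsilon>0$ such that $\dist(U+i,E)\geq\varepsilon$ for all integers $i\geq0$. Set $\gamma=\eta/(4b^2)$, and take $L\geq12/\gamma$ sufficiently large.

We claim that every closed interval $J$ of length $\lambda\in[L2^{-n},1/L]$ has a subinterval of length $\gamma\lambda$ that is disjoint from $K_n$. After an integer translation, $2/\lambda\leq b^s\leq2b^2/\lambda$ on $J$. Then $J\subseteq(-\infty,n]$, and $2/\lambda\leq\varphi'\leq4b^2/\lambda$ on $J$. Since $L$ is large, \eqref{eq:descent} and Lemma~\ref{lem:step} show that every point of $\varphi(K_n\cap J)$ is within $\varepsilon/2$ of $E$. The interval $\varphi(J)$ lies to the right of $U$ and has length at least $2$, so it contains some $U+i$ with $i\geq0$. The preimage of $U+i$ proves the claim.

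Now let $X'\subseteq X$ have diameter $d>0$. If $d\leq L$, any two consecutive elements of $X'$ are at least $d/L$ apart. If $d>L$, apply the claim to $J=[r\min X',r\max X']$. Removing a length $3r$ from each end of the resulting subinterval leaves an interval with no point of $rX'$. Thus $X'$ has a gap of length at least $\gamma d-6\geq\gamma d/2\geq d/L$.
\end{proof}

\section{Branching and Iteration}\label{sec:iteration}

Assume from now on that $A$ omits a positive integer. Take $L$ from Lemma~\ref{lem:gaps} and the corresponding $c$ from Lemma~\ref{lem:sumset}. Define
\[
G(m)=CF(m),
\qquad
k(m)=256\lceil1000\log_2m\rceil,
\]
where $C\geq2$ is a sufficiently large constant.

Let $n\geq m$, with $m$ large. The \emph{children} of a $2^{-jm}$-cell are the $2^{-(j+1)m}$-cells inside it that meet $K_n$. For $0\leq jm\leq n$, each such cell has at most $G(m)$ children. This follows from $K_n\subseteq K_m$ when $j=0$, and from Lemma~\ref{lem:local} otherwise. In particular,
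\begin{equation}\label{eq:submult}
F(n)\leq G(m)^{\lceil n/m\rceil}.
\end{equation}
The next lemma improves this bound.

\begin{lemma}\label{lem:decrement}
If $m$ is large and $k=k(m)$, then
\[
G(km)\leq\max\bigl\{G(m)^{4k/5},\ 2^{-cm/2}G(m)^k\bigr\}.
\]
\end{lemma}

\begin{proof}
Set $a=k/256$, $\ell=am$, and $n=256\ell=km$. By \eqref{eq:parameters}, the corresponding $T$ satisfies $T\sim1000m/22$, so $T/4\geq10m$.

For $s\in K_n\cap[0,1)$ and $0\leq j<k$, let $I_j(s)$ be the $2^{-jm}$-cell containing $s$, and let $\alpha_j(s)$ be its number of children. Call $s$ \emph{typical} if
\[
\prod_{j<k}\alpha_j(s)\geq\frac{F(n)}2.
\]
Starting from $[0,1)$, choose a child uniformly at random $k$ times. The $2^{-n}$-cell containing $s$ is reached with probability $\prod_j\alpha_j(s)^{-1}$. Fewer than $F(n)/2$ cells can have probability greater than $2/F(n)$, so the typical points meet at least $F(n)/2$ of the $2^{-n}$-cells.

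Suppose first that the typical points contain no $\ell$-cluster. Use \eqref{eq:nocluster} between levels $a$ and $64a$, and the bound $G(m)$ at the remaining $193a$ levels. This gives $F(n)\leq12G(m)^{193a}$. Since $G(m)\geq2$ and $a$ is large, we obtain $G(n)\leq G(m)^{4k/5}$.

Otherwise, Lemma~\ref{lem:cluster} provides a typical point $s$, a set $Z$ with $|Z|\geq2^{10m}$, and slopes $D_z$. The range $[1,2^\ell]$ is covered by $\ell2^m\leq2^{2m}$ intervals of the form $[D,(1+2^{-m})D]$ with $1\leq D\leq2^\ell$. Passing to a subset of $Z$, we may assume that all the slopes lie in one such interval and that $|Z|\geq2^{8m}$.

Set $r_j=D2^{-jm}$. Let $j_0$ be the least $j$ with $r_j\leq2^{-2m}$, and let $j_1$ be the least $j$ with $r_j\leq2^{-200\ell}$. Then $1\leq j_0\leq j_1\leq201a<k$. Let $\beta_j$ be the maximum of $|Z\cap I|_{r_{j+1}}$ over all $r_j$-cells $I$. Since $Z\subseteq[0,2)$ and $r_{j_0}>2^{-3m}$, we have $|Z|_{r_{j_0}}\ll2^{3m}$. On the other hand, an $r_{j_1}$-cell contains at most two points of $Z$. The grids are nested, so
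\begin{equation}\label{eq:beta}
\prod_{j_0\leq j<j_1}\beta_j\geq\frac{|Z|_{r_{j_1}}}{|Z|_{r_{j_0}}}\geq2^m.
\end{equation}

Fix $j$ with $j_0\leq j<j_1$, and note that $r_j\leq2^{-2m}$ and $r_{j+1}\geq2^{-n}$. Choose a cell $I$ attaining $\beta_j$, and define
\[
X=\bigl\{\lfloor2^{(j+1)m}y\rfloor:y\in K_n\cap I_j(s)\bigr\},
\qquad
Y=\bigl\{\lfloor z/r_{j+1}\rfloor:z\in Z\cap I\bigr\}.
\]
Then $|X|=\alpha_j(s)$ and $|Y|=\beta_j$. Both sets are $L$-gapped by Lemma~\ref{lem:gaps}. For $X$ we apply that lemma with $r=2^{-(j+1)m}$. For $Y$ we take $r=r_{j+1}$ and use \eqref{eq:copies} with $v=0$.

Let $y\in K_n\cap I_j(s)$, $z\in Z\cap I$, and $v=y-s$. We have
\[
|D_zv|\leq2r_j,
\qquad
|D_zv-Dv|\leq r_{j+1},
\qquad
(D_zv)^2\leq4r_j^2\leq r_{j+1}.
\]
By \eqref{eq:copies}, the point $z+D(y-s)$ is within $3r_{j+1}$ of $K_n$. Since $D=r_{j+1}2^{(j+1)m}$, every point of
\[
r_{j+1}(X+Y)-Ds
\]
is within $5r_{j+1}$ of $K_n$. These points are at least $r_{j+1}$ apart and lie in an interval of length $2r_j$. Lemma~\ref{lem:local}, applied to three adjacent intervals of length $r_j$, now gives $|X+Y|\ll F(m)$. The implied constant does not depend on $C$, so we may assume that it is at most $C$. Lemma~\ref{lem:sumset} yields
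\[
\alpha_j(s)\,\beta_j^c\leq G(m)
\qquad(j_0\leq j<j_1).
\]

Multiply these inequalities, and use $\alpha_j(s)\leq G(m)$ at the other levels. Since $s$ is typical, \eqref{eq:beta} gives
\[
F(n)\leq2\prod_{j<k}\alpha_j(s)\leq2\cdot2^{-cm}G(m)^k.
\]
For large $m$, this implies $G(n)\leq2^{-cm/2}G(m)^k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We derive a contradiction from the assumption that $A$ omits a positive integer. Choose a large integer $m_0$, and define
\[
k_i=k(m_i),
\qquad
m_{i+1}=k_im_i,
\qquad
\rho_i=\frac{\log_2G(m_i)}{m_i}>0.
\]
For $m_0$ large enough, we have $k_{i+1}\leq\frac98k_i$ and $\log m_{i+1}\leq\log m_i+2\log\log m_i$ for all $i$. The second inequality gives $\log m_i\leq\log m_0+2i\log\log m_i$. Hence $k_i\asymp\log m_i\ll i\log i$ for $i\geq2$, and
\begin{equation}\label{eq:diverge}
\sum_i\frac1{k_i}=\infty.
\end{equation}

By Lemma~\ref{lem:decrement},
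\[
\rho_{i+1}\leq\max\Bigl\{\frac45\rho_i,\ \rho_i-\frac c{2k_i}\Bigr\}.
\]
The first term attains the maximum exactly when $k_i\rho_i\leq5c/2$. This must happen for some $i$, since otherwise \eqref{eq:diverge} would eventually make $\rho_i$ negative. When it happens,
\[
k_{i+1}\rho_{i+1}\leq\frac9{10}k_i\rho_i,
\]
so it happens at every later index as well. Therefore $k_i\rho_i\to0$.

Given a large $n$, choose $i$ with $m_i\leq n<m_{i+1}$. Then $\log n\ll k_i$, and \eqref{eq:submult} gives $\log_2F(n)\leq2n\rho_i$. It follows that
\[
\log F(n)=o\Bigl(\frac n{\log n}\Bigr),
\]
which contradicts Lemma~\ref{lem:lower}. Thus $A$ contains every positive integer. Taking $b=2$ and letting $A$ be the set generated from $4$ proves Knuth's conjecture.
\end{proof}

\end{document}
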